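\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Bes}{\dot B^{-1}_{\infty,\infty}}
\newcommand{\one}{\mathbf{1}}

\title{Ill-posedness of the inhomogeneous Navier-Stokes system with bounded density in $L^3$ and in all larger critical spaces}
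\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study incompressible viscous fluids of variable density in $\R^3$. The Fujita-Kato theorem in $\dot H^{1/2}$ is known to hold for every density bounded from above and from below. In $L^3$ and in larger critical spaces, the existing theory asks for a regular or a nearly constant density. We prove that this restriction cannot be removed. For a mixture of two fluids with a large enough density ratio, we construct an arbitrarily small, compactly supported and H\"older continuous initial velocity from which every finite energy weak solution is unbounded in $\Bes$ on every interval $(0,T)$. We also construct an arbitrarily small $L^3$ velocity from which no such solution belongs to any Prodi-Serrin class. In particular, Kato's theorem does not extend to bounded densities, even locally in time.
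\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem for the inhomogeneous incompressible Navier-Stokes system in $\R^3$,
\begin{equation} \label{eq:ins}
\left\{
\begin{array}{rcl}
\p_t\rho + \div(\rho u) &=& 0, \\
\p_t(\rho u) + \div(\rho u\otimes u) - \Delta u + \nabla p &=& 0, \\
\div u &=& 0, \\
(\rho,u)|_{t=0} &=& (\rho_0,u_0),
\end{array}
\right.
\end{equation}
with density $\rho$, velocity $u$ and pressure $p$. It describes mixtures of immiscible fluids, so the natural assumption on $\rho_0$ is that it is measurable and lies between two positive constants. Global weak solutions of finite energy then exist for every divergence-free $u_0\in L^2$, see \cite{lions}. The system and this class of densities are invariant under the scaling
\begin{equation} \label{eq:scaling}
(\rho,u)(t,x) \longmapsto (\rho,\ell u)(\ell^2t,\ell x).
\end{equation}
A space of initial velocities is called critical if its norm is invariant as well. When $\rho\equiv1$, small data generate global solutions which stay bounded in each of the critical spaces
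\begin{equation} \label{eq:chain}
\dot H^{1/2} \subset L^3 \subset \dot B^{3/p-1}_{p,\infty} \subset BMO^{-1}, \qquad 3<p<\infty,
\end{equation}
by the works of Fujita and Kato \cite{fk}, Kato \cite{kato}, Cannone, Meyer and Planchon (see \cite{cannone}) and Koch and Tataru \cite{kt}. All these spaces embed in $\Bes$, the largest critical space, where Bourgain and Pavlovi\'c \cite{bp} proved norm inflation.

Much effort has gone into extending this theory to bounded densities. For spaces built on $L^2$ the extension has been achieved. After the result of Paicu, Zhang and Zhang \cite{pzz} for $H^1$ velocities, Zhang \cite{zhang} obtained global solutions for small data in $\dot B^{1/2}_{2,1}$, and Danchin and Wang \cite{dw} proved that they are unique. Hao, Shao, Wei and Zhang \cite{hswz} then established the Fujita-Kato theorem in $\dot H^{1/2}$, and existence was extended to $\dot B^{1/2}_{2,\infty}$ in \cite{hswzz}. None of these results restricts the ratio $\sup\rho_0/\inf\rho_0$.

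For spaces built on $L^p$ with $p>2$ the situation is different. The results known to us assume that the density is close to a constant \cite{dm,hpz,dw,hswzz} or that it has some regularity \cite{agz}; see also \cite{vmo} for recent work on velocities in $VMO^{-1}$. This leaves open whether Kato's theorem, or any later step of (\ref{eq:chain}), holds for general bounded densities. We show that none of them does.

\begin{theorem} \label{thm:1}
There exists $K_0>1$ with the following property. For any $K\geq K_0$ and $\eps>0$, there are an open subset $D$ of the unit ball and a divergence-free field $u_0$, supported in that ball, with
\[ \|u_0\|_{C^{0,1/100}(\R^3)} \leq \eps, \]
such that for any $T>0$, any weak solution of (\ref{eq:ins}) on $[0,T]$ with data $\rho_0 = 1+(K-1)\one_D$ and $u_0$ satisfies
\[ \operatorname*{ess\,sup}_{0<t<T} \|u(t)\|_{\Bes} = \infty. \]
\end{theorem}

Both $u_0$ and $\rho_0u_0$ are small in $L^1\cap L^\infty$, so the result does not come from a bad definition of the initial momentum. The velocity is also small in $\dot B^{3/p-1}_{p,1}$ for every $p>300/101$. Hence the smallness of the density variations cannot be removed from the theorem of \cite{dw}, which covers $1<p<3$. Conversely, that theorem explains why $K$ has to stay away from $1$.

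The velocity is concentrated by the pressure. At large scales the pressure solves an equation $\div(A\nabla p)=0$, in which $A$ plays the role of $1/\rho$. If $A$ is real, then $\nabla p$ may fail to be in $L^3$, as in Meyers' example \cite{meyers}. But the critical quantity $R^{-1}\int_{B_R}|\nabla p|^2$ still tends to zero with $R$, by the De Giorgi-Nash theorem, so real coefficients cannot explain Theorem \ref{thm:1}. We use densities which oscillate at the viscous scale. They produce a Darcy law with memory, as in \cite{allaire}, and $A$ becomes complex after a Laplace transform in time.

De Giorgi's theorem is known to fail for general complex coefficients \cite{mnp,frehse}. We need it to fail for the special ones that a fluid can produce at a Laplace frequency of positive real part. For this we borrow a fact from circuit theory: a passive network of resistors and capacitors can have a voltage gain larger than one \cite{epstein}. We realize a self-similar network of this type by a medium of high contrast, in the spirit of \cite{borcea}, with viscous friction and inertia as the two kinds of elements.

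To pass from smooth to two-valued densities we use a qualitative form of the idea on which Leblond \cite{leblond} based his analysis of the Stokes-transport system in domains without an explicit Green function. The velocity is controlled by energy estimates alone. The rough part of the density is controlled in a negative Sobolev norm, which is dual to the energy norm, so it is never differentiated. In \cite{leblond} this pairing gives a contraction. Here, together with a transport estimate for the smooth part, it shows that a test function designed for a smooth frozen density remains effective for a discontinuous moving one, which gives a lower bound on every weak solution.

The same lower bound reaches space-time norms. When $\rho\equiv1$, Kato's solution belongs to Prodi-Serrin classes such as $L^5((0,T)\times\R^3)$, see \cite{giga}, and this is how one proves that all weak solutions coincide with it. For bounded densities, all these classes can be lost at once.

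\begin{theorem} \label{thm:2}
For any $K\geq K_0$ and $\eps>0$, there are an open subset $D$ of the unit ball and a divergence-free field $u_0$, supported in that ball, with $\|u_0\|_{L^3}\leq\eps$, such that for any $T>0$, any weak solution of (\ref{eq:ins}) on $[0,T]$ with data $\rho_0 = 1+(K-1)\one_D$ and $u_0$ satisfies
\[ u\notin L^q(0,T;L^r(\R^3)) \quad\text{whenever}\quad \frac2q+\frac3r=1, \quad 3\leq r\leq\infty. \]
\end{theorem}

Our results concern the existence of solutions in critical classes. They do not say whether the weak solutions are unique, or whether they are regular at positive times. The constant $K_0$ is not computed, and the H\"older exponent is not optimized.

Section \ref{sec:linear} deals with the Stokes problem with a frozen density, and constructs the density and the test functions. Section \ref{sec:nonlinear} deals with the full system. It contains the stability estimates, the construction of the data and the proofs of both theorems. Three elementary lemmas are proved in the appendix.

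\subsection*{Definitions and notations}
A \emph{weak solution} of (\ref{eq:ins}) on $[0,T]$ is a pair
\[ \rho\in L^\infty((0,T)\times\R^3), \qquad u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1), \qquad \div u=0, \]
which solves the continuity equation with datum $\rho_0$ in the sense of distributions, and satisfies for almost every $t$
\begin{gather}
\int(\rho u\cdot\Phi)(t) - \int\rho_0u_0\cdot\Phi(0) = \int_0^t\!\!\int \rho u\cdot\p_t\Phi + (\rho u\otimes u-\nabla u):\nabla\Phi, \label{eq:weak} \\
\int(\rho|u|^2)(t) + 2\int_0^t\!\!\int|\nabla u|^2 \leq \int\rho_0|u_0|^2. \label{eq:energy}
\end{gather}
Here $\Phi\in C^\infty_c([0,T]\times\R^3)$ is any divergence-free field. It may be complex valued, and dot products are always bilinear. We use the norm $\|u\|_{\Bes}=\sup_{s>0}s^{1/2}\|e^{s\Delta}u\|_{L^\infty}$.

The canonical basis is $(e_1,e_2,e_3)$, and $\nabla'=(\p_1,\p_2,0)$. The unit ball is $\mathbf B$. Averages over $\T=\R/\Z$ and over a set $N$ are written $\langle\cdot\rangle$ and $\langle\cdot\rangle_N$. The letters $C$ and $c$ denote positive constants which may change between occurrences.

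\section{A focusing density for the Stokes problem} \label{sec:linear}

We look for a density $\bar\rho$, a number $\lambda$ with $\Re\lambda>0$ and an approximate solution of
\[ \lambda\bar\rho\,\phi-\Delta\phi+\nabla\Pi=0, \qquad \div\phi=0, \]
which is square integrable at infinity but decays more slowly than $|x|^{-2}$.

\subsection{Preliminaries on laminates}

Let $\Re\lambda>0$. A \emph{profile} is a smooth positive function $\varrho$ of $y\in\T$, to be thought of as a density depending on $x_3$ only. By the Lax-Milgram lemma there is a unique periodic solution $W$ of
\begin{equation} \label{eq:cell}
\lambda\varrho W-\p_y^2W=1.
\end{equation}
We associate with $\varrho$ the matrix
\begin{equation} \label{eq:A}
A[\varrho]=\operatorname{diag}(a,a,b), \qquad a=\langle W\rangle, \quad b=\frac1{\lambda\langle\varrho\rangle}.
\end{equation}
Both $W$ and $A$ depend smoothly on $\varrho$. Multiplying (\ref{eq:cell}) by $\overline W$ gives
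\begin{equation} \label{eq:cellenergy}
\overline a=\lambda\langle\varrho|W|^2\rangle+\langle|\p_yW|^2\rangle.
\end{equation}
Hence $a$ and $b$ have positive real parts. A constant profile gives $A=(\lambda\varrho)^{-1}I$, which has the phase of $1/\lambda$. In contrast, a light fluid between heavy layers is governed by friction, and then $a$ is almost real. The next lemma is proved in appendix \ref{ap:laminate}.

\begin{lemma} \label{lem:laminate}
For any $\lambda$ with $\Re\lambda>0$, there are non-constant profiles for which $a/|a|$ is arbitrarily close to $1$.
\end{lemma}

\subsection{A slowly decaying pressure}

We fix $\Lambda=20$ and write $\R^3_*=\R^3\setminus\{0\}$.

\begin{proposition} \label{prop:pressure}
There exist $\lambda\in\C$ with $\Re\lambda>0$, $K_0>1$, $\beta\in(\frac1{40},\frac1{30})$, $z\in\C$ with $|z|=\Lambda^{\beta-1}$, and smooth functions $\varrho:\R^3_*\times\T\to[1,K_0]$ and $\pi:\R^3_*\to\C$, with $\pi\not\equiv0$, such that
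\[ \varrho(\Lambda x,y)=\varrho(x,y), \qquad \pi(\Lambda x)=z\,\pi(x), \qquad \div(A\nabla\pi)=0 \quad\text{in }\R^3_*, \]
where $A(x)=A[\varrho(x,\cdot)]$. Moreover $\varrho(x,\cdot)$ is non-constant for every $x$.
\end{proposition}

The model for the construction is a network with one node at each scale $\Lambda^j$. Node $j$ is joined to node $j+1$ by a frictional element and to node $j+4$ by an inertial one. The next lemma, proved in appendix \ref{ap:geometry}, places this network in space. The left and right faces of a cube are those with outer normals $-e_1$ and $e_1$.

\begin{lemma} \label{lem:geometry}
There are a connected Lipschitz open set $N$ and two open cubes $E_1,E_4$ with edges parallel to the axes, all relatively compact in $\R^3_*$, with the following properties. The closures of the sets $\Lambda^jN$, $\Lambda^jE_1$, $\Lambda^jE_4$, $j\in\Z$, are pairwise disjoint, except that $\Lambda^j\overline{E_k}$ meets $\Lambda^j\overline N$ exactly along its left face and $\Lambda^{j+k}\overline N$ exactly along its right face. The interior $\mathcal N$ of the union of these closures is a locally Lipschitz open subset of $\R^3_*$.
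\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:pressure}]
With any $z\neq0$ we associate $w=1/(\Lambda z)$, the real number $\beta=\beta(z)$ such that $|z|=\Lambda^{\beta-1}$, and
\[ G(z)=(1+z+z^2+z^3)(1+w+w^2+w^3). \]

\paragraph{The network :} Let $z_*$ correspond to $w_*=0.2+0.9i$. Then
\[ \beta(z_*)=\frac{\log(1/0.85)}{2\log20}=0.0271\ldots, \qquad 1+w_*+w_*^2+w_*^3=-0.048+0.639i. \]
Since $|z_*|<1/18$, we have $|z_*+z_*^2+z_*^3|<1/17$, so $\Re G(z_*)<-0.048+0.65/17<0$. We set
\[ \lambda=-G(z_*). \]
Let $c_1,c_4$ be the side lengths of the cubes. Let $\varrho_1$ be a profile given by Lemma \ref{lem:laminate}, with coefficient $a=a_1$. Let $\varrho_4$ be the constant profile $c_4/(c_1|a_1|)$, whose coefficient is $a_4=1/(\lambda\varrho_4)$. The characteristic function of the network is
\[ Y(z):=\sum_{k\in\{1,4\}}c_ka_k(1-z^k)(1-w^k)=\frac{c_1|a_1|}{\lambda}(1-z)(1-w)\Big(G(z)-\frac{a_1}{|a_1|}G(z_*)\Big). \]
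The map $G$ is holomorphic and non-constant, hence open. Taking $a_1/|a_1|$ close enough to $1$, we obtain a zero $z_0$ of $Y$ as close to $z_*$ as we wish. We can therefore fix $\varrho_1$ and a small closed disc $\mathcal Z$ centered at $z_0$ such that
\[ Y(z_0)=0, \qquad m:=\min_{\p\mathcal Z}|Y|>0, \qquad \tfrac1{40}<\beta(z)<\tfrac1{30}\quad\text{on }\mathcal Z. \]
All constants below are uniform with respect to $z\in\mathcal Z$.

\paragraph{Variational setting :} Let $V_z$ be the space of $\pi\in H^1_{\mathrm{loc}}(\R^3_*)$ such that $\pi(\Lambda x)=z\pi(x)$. Its norm $\|\cdot\|$ is the $H^1$ norm on the shell $F=\{1<|x|<\Lambda\}$. Let $A$ be a bounded field of diagonal matrices, invariant under $x\mapsto\Lambda x$, whose diagonal entries have real parts bounded from below by a positive constant. We set
\[ B_A(\pi,\vphi)=\int_FA\nabla\pi\cdot\nabla\vphi, \qquad \pi\in V_z, \quad \vphi\in V_w. \]
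Since $\Lambda zw=1$, the measure $A\nabla\pi\cdot\nabla\vphi\ud x$ is invariant under the dilation, and $F$ may be replaced by any fundamental domain. If $B_A(\pi,\cdot)=0$, then $\div(A\nabla\pi)=0$ in $\R^3_*$. This follows by testing against $\sum_jw^{-j}\vphi_0(\Lambda^j\cdot)$ for $\vphi_0\in C^\infty_c(\R^3_*)$.

Write $z=\Lambda^\mu$, with $\mu=\beta-1+i\omega$ holomorphic near $\mathcal Z$. The substitution $\pi=|x|^\mu f$, $\vphi=|x|^{-1-\mu}g$ turns $B_A$ into a holomorphic family of bilinear forms on $V_1$, which is the space $H^1$ of the compact manifold $\R^3_*/\Lambda^{\Z}$. Its principal part is coercive for $g=\overline f$ and the other terms are compact. Thus it satisfies G\aa rding's inequality and is Fredholm of index zero.

For $A=I$ the whole form is coercive. Indeed, in the variables $s=\log|x|$ and $x/|x|\in\mathbf S^2$, the choice $g=\overline f$ gives
\begin{equation} \label{eq:coercive}
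\Re B_I(\pi,\vphi)=\int_0^{\log\Lambda}\!\!\int_{\mathbf S^2}|\p_sf+i\omega f|^2+|\nabla_{\mathbf S^2}f|^2+\beta(1-\beta)|f|^2\geq c\|\pi\|^2,
\end{equation}
because the cross terms add up to $-\frac12\p_s|f|^2$. The same substitution provides bounded extension operators from $N$ and from $\mathcal N$, with values in $V_z$ or in $V_w$.

We shall consider the problem
\begin{equation} \label{eq:source}
\pi\in V_z, \quad Q\in\C, \qquad B_A(\pi,\vphi)=Q\langle\vphi\rangle_N \quad\text{for all }\vphi\in V_w,
\end{equation}
and we write $P=\langle\pi\rangle_N$. We say that $A$ \emph{imitates the network} if for every $z\in\mathcal Z$, every solution of (\ref{eq:source}) with $\pi\neq0$ satisfies
\begin{equation} \label{eq:imitate}
|Q-Y(z)P|<\frac m2|P|.
\end{equation}

\paragraph{High contrast :} For $n\geq1$, we use the constant profile $1/n$ on the dilates of $N$, the profile $\varrho_k$ on the dilates of $E_k$, and the constant profile $n$ outside $\mathcal N$. The resulting field $A_n$ equals $(n/\lambda)I$ on $N$ and $(n\lambda)^{-1}I$ outside $\mathcal N$. We claim that it imitates the network for $n$ large. Let $(\pi,Q)$ solve (\ref{eq:source}). We use four test functions, and the constants do not depend on $n$.

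First, let $\vphi\in V_w$ extend $\overline{\pi-P}$ from $N$. It has zero average on $N$, and $\|\vphi\|\leq C\|\nabla\pi\|_{L^2(N)}$ by Poincar\'e's inequality. We get $n\|\nabla\pi\|_{L^2(N)}^2\leq C\|\pi\|\|\vphi\|$. Hence $\pi-P$ has an extension $\pi_1\in V_z$ from $N$ with
\[ \|\pi_1\|\leq C\|\pi\|/n. \]

Second, let $\chi_z\in V_z$ be equal to $1$ on $N$ and affine in $x_1$ on each cube, with $\|\chi_z\|\leq C$. On $E_k$ it goes from $1$ to $z^k$. The function $\pi_2=\pi-P\chi_z-\pi_1$ vanishes on all the dilates of $N$. So there is $\vphi\in V_w$, equal to $0$ on $N$ and to $\overline{\pi_2}$ on $E=E_1\cup E_4$, with $\|\vphi\|\leq C\|\nabla\pi_2\|_{L^2(E)}$. On each cube $A_n\nabla\chi_z$ is a constant multiple of $e_1$, and $\p_1\vphi$ has zero integral. Equation (\ref{eq:source}) therefore gives $\|\nabla\pi_2\|^2_{L^2(E)}\leq C(\|\pi_1\|+\|\pi\|/n)\|\vphi\|$, and we deduce
\begin{equation} \label{eq:close}
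\|\pi-P\chi_z\|_{H^1(N\cup E)}\leq C\|\pi\|/n.
\end{equation}

Third, let $\tilde\pi\in V_z$ extend $\pi$ from $\mathcal N$, and write $\pi-\tilde\pi=|x|^\mu f$. The function $\vphi=|x|^{-1-\mu}\overline f$ vanishes on $\mathcal N$, so (\ref{eq:source}) reads $B_I(\pi,\vphi)=0$. Applying (\ref{eq:coercive}) to $\pi-\tilde\pi$, we find $\|\pi\|\leq C\|\tilde\pi\|\leq C\|\pi\|_{H^1(N\cup E)}$. Together with (\ref{eq:close}), this gives $\|\pi\|\leq C|P|$ for $n$ large.

Last, we take $\vphi=\chi_w$, whose gradient vanishes on $N$. Since $\int_EA_n\nabla\chi_z\cdot\nabla\chi_w=Y(z)$, estimate (\ref{eq:close}) yields
\[ |Q-Y(z)P|\leq C\|\pi\|/n\leq C|P|/n. \]
If $\pi\neq0$ then $P\neq0$, and the claim follows. We now fix such an $n$.

\paragraph{Smoothing :} We approximate the indicator functions of the four regions, almost everywhere, by smooth partitions of unity which are invariant under the dilation and everywhere positive. The corresponding convex combinations $\varrho^j(x,y)$ of the four profiles are smooth, and non-constant in $y$ for every $x$. The fields $A^j=A[\varrho^j]$ are smooth, bounded and elliptic uniformly in $j$, and they converge to $A_n$ almost everywhere.

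At least one of them imitates the network. Otherwise there are $z_j\in\mathcal Z$ and solutions $(\pi_j,Q_j)$ of (\ref{eq:source}) for $A^j$ which violate (\ref{eq:imitate}), with $\|\pi_j\|_{L^2(F)}=1$. Testing against $\chi_{w_j}$ gives $|Q_j|\leq C\|\pi_j\|$, and G\aa rding's inequality gives $\|\pi_j\|^2\leq C+C|Q_j|$. Along a subsequence, $z_j$ and $Q_j$ converge, and $\pi_j$ converges weakly in $H^1_{\mathrm{loc}}$ and strongly in $L^2_{\mathrm{loc}}$. The limit is a non-zero solution of (\ref{eq:source}) for $A_n$ which violates (\ref{eq:imitate}). This is impossible.

\paragraph{Conclusion :} Let $A=A^j$ imitate the network. Suppose that for every $z\in\mathcal Z$, the only solution of (\ref{eq:source}) with $Q=0$ is $\pi=0$. By the Fredholm alternative there is then a unique solution with $Q=1$, and its average $P(z)$ is holomorphic near $\mathcal Z$. Inequality (\ref{eq:imitate}) gives $|P|<2/m$ on $\p\mathcal Z$ and $|P(z_0)|>2/m$, against the maximum principle.

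So for some $z\in\mathcal Z$ there is a non-zero $\pi\in V_z$ with $\div(A\nabla\pi)=0$. It is smooth by elliptic regularity. Finally, (\ref{eq:cell}) and (\ref{eq:A}) only involve the product $\lambda\varrho$. Multiplying $\varrho^j$ and dividing $\lambda$ by the same large constant, we obtain $\varrho\geq1$.
\end{proof}

\begin{remark}
For real elliptic coefficients, a solution which tends to zero at infinity is $O(|x|^{-1})$, by comparison with the Green function \cite{lsw}. The inequality $\beta>0$ is thus due to the difference of phase between friction and inertia.
\end{remark}

\subsection{Test functions and initial velocities}

The objects of Proposition \ref{prop:pressure} are now fixed. We set
\[ \sigma=\Re\lambda, \qquad \kappa=2-\beta, \qquad \bar\rho(x)=\varrho(x,x_3). \]
The density $\bar\rho$ takes values in $[1,K_0]$, and its gradient is bounded on $\{|x|\geq1/2\}$.

\begin{proposition} \label{prop:test}
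There exist $R_0\geq4$ and $C$ such that the following holds for $R\geq R_0$, $1\leq S\leq R/2$ and $M\geq160$. Let $\Omega=\{S<|x|<MR\}$. There are smooth divergence-free fields $v_R$ and $\phi$, the first real and supported in $\{R\leq|x|\leq80R\}$, the second compactly supported in $\Omega$, such that
\begin{equation} \label{eq:pair}
|v_R|+|\nabla v_R|\leq CR^{-1-\beta}, \qquad |\phi|+|\nabla\phi|\leq C|x|^{-\kappa}, \qquad \Big|\int\bar\rho\,v_R\cdot\phi\Big|\geq1,
\end{equation}
and
\begin{equation} \label{eq:resolvent}
\lambda\bar\rho\,\phi-\Delta\phi+\nabla\Pi=g+g'+g''.
\end{equation}
Here $\Pi,g,g',g''\in C^\infty_c(\Omega)$, the field $g$ vanishes for $|x|\geq2S$, and
\begin{equation} \label{eq:residual}
|g|+S^2|\nabla^2g|\leq CS^{-\kappa}, \qquad \|g'\|_{L^2}\leq C(MR)^{\beta-1/2}, \qquad |g''|\leq C|x|^{-\kappa-1}.
\end{equation}
\end{proposition}

\begin{proof}
We write $O_k$ for any smooth function $f(x,y)$ on $\{|x|\geq1\}\times\T$ such that $|\p_x^\alpha\p_y^jf|\leq C_{\alpha,j}|x|^{k-|\alpha|}$ for all $\alpha$ and $j$, uniformly in $R,S,M$. Such functions are evaluated at $y=x_3$. A derivative $\p_i$ then acts as $\delta_{i3}\p_y$, up to a term $O_{k-1}$. By self-similarity, $\varrho$, $W$, $1/a$, $A$ and $A^{-1}$ are $O_0$, the pressure $\pi$ is $O_{1-\kappa}$, and $J=-A\nabla\pi$ is $O_{-\kappa}$.

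\paragraph{The test function :} Since $\kappa<2$, the integral
\[ \Psi(x)=\int_0^1sJ(sx)\times x\ud s \]
converges with all its derivatives, and $\Psi=O_{1-\kappa}$. Since $\div J=0$, we have $\curl\Psi=\int_0^1\p_s\big(s^2J(sx)\big)\ud s=J$. Let $\chi=O_0$ be a cut-off in $C^\infty_c(\Omega)$, equal to $1$ for $2S\leq|x|\leq MR/2$. Let $\Theta$ and $\Xi$ be the periodic primitives in $y$, with zero average, of $W/a-1$ and of $\lambda(\varrho-\langle\varrho\rangle)$. We define
\[ \tilde J=\curl(\chi\Psi), \qquad \phi=\tilde J-\curl\big(\Theta\,e_3\times\tilde J\big), \qquad \Pi=\chi\pi-\Xi\tilde J_3. \]
Then $\div\phi=0$ and
\begin{equation} \label{eq:leading}
\phi=\Big(\frac Wa\tilde J_1,\frac Wa\tilde J_2,\tilde J_3\Big)+O_{-\kappa-1}.
\end{equation}
By (\ref{eq:cell}),
\[ \lambda\bar\rho\,\phi-\Delta\phi=\Big(\frac{\tilde J_1}a,\frac{\tilde J_2}a,\lambda\varrho\tilde J_3\Big)+O_{-\kappa-1}=A^{-1}\tilde J+\nabla(\Xi\tilde J_3)+O_{-\kappa-1}. \]
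We call $g''$ the last remainder. Then (\ref{eq:resolvent}) holds with
\[ g+g'=A^{-1}\tilde J+\nabla(\chi\pi)=A^{-1}(\nabla\chi\times\Psi)+\pi\nabla\chi. \]
This field is $O_{-\kappa}$ and does not depend on $y$. We call $g$ its part in $\{|x|\leq2S\}$ and $g'$ its part in $\{|x|\geq MR/2\}$. This gives (\ref{eq:residual}).

\paragraph{The velocity :} Let $\chi_R=O_0$ be a non-negative cut-off, supported in $\{R<|x|<80R\}$ and equal to $1$ for $2R\leq|x|\leq40R$. We set
\[ v=-\curl\big(\chi_R\,\overline{\p_yW}\,e_3\times\overline{\nabla\pi}\big)=\chi_R\,\overline{\p_y^2W}\;\overline{\nabla'\pi}+O_{-\kappa-1}. \]
On the support of $v$ we have $\tilde J=J$, so the leading term of (\ref{eq:leading}) has horizontal part $-W\nabla'\pi$. Recall that $\lambda\varrho W=1+\p_y^2W$. A term $O_k$ with zero average in $y$ is an $x_3$-derivative up to a term $O_{k-1}$. Therefore
\[ \lambda\int\bar\rho\,v\cdot\phi=-\int\chi_R\,\Gamma+O(R^{2-2\kappa}), \qquad \Gamma=\langle|\p_y^2W|^2\rangle\,|\nabla'\pi|^2. \]

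The first factor of $\Gamma$ is positive everywhere, because $\varrho(x,\cdot)$ is non-constant. The second is not identically zero, because $\pi$ is non-zero and tends to zero at infinity. Since $\Gamma(\Lambda x)=\Lambda^{-2\kappa}\Gamma(x)$, it follows that $\int\chi_R\Gamma\geq cR^{3-2\kappa}$. For $R$ large, we obtain (\ref{eq:pair}) by taking for $v_R$ the real or the imaginary part of $CR^{2\kappa-3}v$.
\end{proof}

\section{Ill-posedness of the coupled system} \label{sec:nonlinear}

Throughout this section $K\geq K_0$ is fixed, and constants may depend on it. It suffices to treat $T\leq1$.

\subsection{Preliminaries on transport and energy}

We recall the following facts from DiPerna and Lions \cite{dl}. Let $u\in L^2(0,T;H^1(\R^3))$ be divergence-free. For any $f_0\in L^\infty$, the problem
\begin{equation} \label{eq:transport}
\p_tf+\div(fu)=0, \qquad f(0)=f_0,
\end{equation}
has a unique bounded solution. It is weakly-$*$ continuous in time and satisfies $f(t,X(t,x))=f_0(x)$, where the flow $X$ preserves the Lebesgue measure and almost every trajectory is an integral curve of $u$. In particular the comparison principle holds.

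We need two stability estimates. The second is a qualitative analogue of those of \cite[Section 2.2]{leblond} for velocities which are only in the energy class. The proof of the second is the usual compactness argument for the density, see \cite{lions}.

\begin{lemma} \label{lem:transport}
Let $f$ solve (\ref{eq:transport}), with $T\leq1$.

1. If $f_0$ is smooth and $\nabla f_0$ is supported in a ball $B$, then for $2\leq r\leq\infty$,
\[ \|f(t)-f_0\|_{L^r}\leq\|\nabla f_0\|_{L^\infty}\int_0^t\|u(s)\|_{L^r(B)}\ud s. \]

2. For any $C_0,\eta>0$ there is $\eta'>0$, depending only on $C_0$ and $\eta$, such that
\[ \|u\|_{L^2(0,T;H^1)}+\|f_0\|_{L^\infty}\leq C_0, \quad \|f_0\|_{H^{-1}(\R^3)}\leq\eta' \quad\Longrightarrow\quad \sup_{0\leq t\leq T}\|f(t)\|_{H^{-1}(\mathbf B)}\leq\eta. \]
\end{lemma}

\begin{proof}
We have $(f(t)-f_0)(X(t,x))=-\int_0^t(u\cdot\nabla f_0)(s,X(s,x))\ud s$. The first point follows from Minkowski's inequality.

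For the second, we extend $u$ by zero and take $T=1$. Consider sequences $u_k,f_k$ satisfying the bound by $C_0$, with $f_k(0)\to0$ in $H^{-1}$. The equation gives
\[ \|f_k(t)-f_k(s)\|_{H^{-1}}\leq C_0\int_s^t\|u_k\|_{L^2}\leq C_0^2|t-s|^{1/2}. \]
By Ascoli's theorem, a subsequence of $f_k$ converges to some bounded $f$ in $C([0,1];H^{-1}(B))$ for every ball $B$. We may also assume that $u_k\rightharpoonup u$ in $L^2(0,1;H^1)$. Then $f_ku_k\to fu$ in the sense of distributions, so $f$ solves (\ref{eq:transport}) with zero datum, and $f=0$. This excludes any sequence of counterexamples.
\end{proof}

The next lemma localizes the energy for short times. It is proved in appendix \ref{ap:energy}.

\begin{lemma} \label{lem:energy}
Let $U\in C^\infty_c(\R^3)$ be real and divergence-free, and let $C_0>0$. There is $C(U)\geq1$, depending only on $U$, $K$ and $C_0$, such that any weak solution with $1\leq\rho_0\leq K$ and $\|u_0\|_{L^2}\leq C_0$ satisfies, for almost every $t$,
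\[ \|u(t)-U\|_{L^2}^2\leq K\|u_0-U\|_{L^2}^2+C(U)\,t. \]
\end{lemma}

\subsection{Construction of the data and main estimate} \label{sec:data}

The data are sums of \emph{blocks} supported in the balls $B_n=B(x_n,d_n)$, $n\geq1$, where $x_n=2^{-n}e_1$ and $d_n\leq2^{-n-2}$. These balls are disjoint and contained in $\mathbf B$. The number $M\geq160$ depends only on $K$ and is fixed in the proof of Proposition \ref{prop:main}.

The $n$-th block has three parameters, subject to
\begin{equation} \label{eq:param}
R_n\geq R_0, \qquad 1\leq S_n\leq R_n^{1/2}, \qquad R_n^{\beta-1/2}\leq L_n\leq R_n^\beta.
\end{equation}
We denote by $\Omega_n,\phi_n,g_n,g_n',g_n''$ the objects given by Proposition \ref{prop:test}. We also set
\[ H_n=L_nR_n^{1/2-\beta}\in[1,R_n^{1/2}], \qquad \ell_n=\frac{d_n}{2MR_n}, \qquad \xi=\frac{x-x_n}{\ell_n}, \qquad \tau=\frac t{\ell_n^2}. \]
In the variable $\xi$, the ball $B_n$ is $\{|\xi|<2MR_n\}$.

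\paragraph{The velocity :} We define
\[ u_0=\sum_nU_n, \qquad U_n(x)=\ell_n^{-1}L_nv_{R_n}(\xi). \]
By (\ref{eq:pair}),
\begin{equation} \label{eq:Un}
\|U_n\|_{L^2}^2\leq C\ell_nH_n^2\leq Cd_n, \qquad \|U_n\|_{L^3}\leq CL_nR_n^{-\beta}.
\end{equation}
So $\|u_0\|_{L^2}\leq C_0$, with $C_0$ independent of all the choices. We use this $C_0$ in Lemma \ref{lem:energy} and require, for $n\geq2$,
\begin{equation} \label{eq:dn}
d_n\leq\ell_{n-1}/2, \qquad d_n\,C(U_1+\dots+U_{n-1})\leq1.
\end{equation}
These conditions only involve the earlier blocks. Hence we can choose $d_n$ first, and then choose freely any parameters satisfying (\ref{eq:param}).

\paragraph{The density :} Let $\zeta_n$ be a cut-off with values in $[0,1]$, supported in $\{1/2<|\xi|<2MR_n\}$ and equal to $1$ for $1\leq|\xi|\leq MR_n$, with $|\nabla\zeta_n|\leq C$. The function
\[ h_n(x)=\zeta_n(\xi)\big(\bar\rho(\xi)-1\big) \]
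is smooth and takes values in $[0,K-1]$. It is therefore a weak-$*$ limit, and so a strong $H^{-1}$ limit, of functions $(K-1)\one_{D_n}$, where $D_n\subset B_n$ is a finite union of open cubes. We take
\[ \rho_0=1+(K-1)\one_D, \qquad D=\bigcup_nD_n, \]
with sets $D_n$ given by the next proposition.

For a weak solution $(\rho,u)$ on $[0,T]$ we write
\[ u_n(\tau,\xi)=\ell_nu(t,x), \qquad T_n=T/\ell_n^2. \]
Scalar functions keep their names in the variables $(\tau,\xi)$. By (\ref{eq:scaling}), the pair $(\rho,u_n)$ is a weak solution on $[0,T_n]$.

\begin{proposition} \label{prop:main}
One can choose $M$, and then for any parameters as above the sets $D_n$, so that the following holds. Let $(\rho,u)$ be a weak solution on $[0,T]$ with data $(\rho_0,u_0)$. If $R_n$ exceeds a constant depending only on $K$ and $T$, then
\begin{equation} \label{eq:main}
L_n\leq C\int_0^{T_n}e^{-\sigma\tau}\bigg(\Big|\int u_n\cdot g_n\Big|+\int_{\Omega_n}\frac{|u_n|}{|\xi|^{\kappa+1}}+\int_{\Omega_n}\frac{|u_n|^2+\delta_n^2}{|\xi|^\kappa}\bigg)\ud\tau.
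\end{equation}
Here $\delta_n$ is a function such that, for almost every $\tau$ and all $2\leq r\leq\infty$,
\begin{equation} \label{eq:bounds}
\|u_n(\tau)\|_{L^2(\Omega_n)}+\|\delta_n(\tau)\|_{L^2}\leq CH_n(1+\tau)^2, \qquad \|\delta_n(\tau)\|_{L^r}\leq C\int_0^\tau\|u_n\|_{L^r}.
\end{equation}
The constant $C$ depends only on $K$.
\end{proposition}

\begin{proof}
We estimate the energy near the block, then the motion of the density, and finally we test the momentum equation.

\paragraph{Local energy :} We apply Lemma \ref{lem:energy} with $U=U_1+\dots+U_{n-1}$, which vanishes on $B_n$. By (\ref{eq:Un}) and (\ref{eq:dn}), $\sum_{k>n}\|U_k\|_{L^2}^2\leq C\ell_n$. The rescaling divides squared $L^2$ norms of velocities by $\ell_n$. Since $H_n\geq1$, we obtain
\begin{equation} \label{eq:local}
\|u_n(\tau)\|^2_{L^2(|\xi|<2MR_n)}\leq CH_n^2+C+C(U)\ell_n\tau\leq CH_n^2(1+\tau),
\end{equation}
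with $C$ independent of $M$.

\paragraph{Motion of the density :} Let $\psi_0$ be a smooth function with values in $[0,1]$, equal to $0$ for $|\xi|\leq MR_n$ and to $1$ outside $B_n$, with $|\nabla_\xi\psi_0|\leq C$. Let $h$, $f$ and $\psi$ be the solutions of (\ref{eq:transport}) with data $h_n$, $(K-1)\one_{D_n}-h_n$ and $\psi_0$ respectively. The comparison principle gives
\[ 0\leq\rho-1-h-f\leq(K-1)\psi. \]
On $\Omega_n$ we have $1+h_n=\bar\rho$ and $\psi_0=0$. Hence
\begin{equation} \label{eq:delta}
|\rho-\bar\rho-f|\leq\delta_n:=|h-h_n|+(K-1)|\psi-\psi_0| \quad\text{on }\Omega_n.
\end{equation}
In the variable $\xi$, the gradients of $h_n$ and $\psi_0$ are bounded by $C$ and supported in $B_n$. So (\ref{eq:bounds}) follows from (\ref{eq:local}) and the first point of Lemma \ref{lem:transport}, after rescaling.

The rough part $f$ will only appear through
\[ I_n=\Big|\int f(0)\,L_nv_{R_n}\cdot\phi_n\ud\xi\Big|+|\lambda|\int_0^{T_n}\Big|\int f\,u_n\cdot\phi_n\ud\xi\Big|\ud\tau. \]
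By (\ref{eq:energy}), $\|u\|_{L^2(0,T;H^1)}$ is bounded independently of $D$. Returning to the original variables and using the duality between $H^{-1}(\mathbf B)$ and $H^1_0(\mathbf B)$, we get
\[ I_n\leq C_n\sup_{0\leq t\leq T}\|f(t)\|_{H^{-1}(\mathbf B)}, \]
where $C_n$ does not depend on $D$, on $T$ or on the solution. By the second point of Lemma \ref{lem:transport}, we can choose $D_n$ so that $I_n\leq L_n/4$ for every weak solution, whatever the other sets $D_k$ are.

\paragraph{The momentum equation :} We use (\ref{eq:weak}) for $(\rho,u_n)$ with $\Phi=e^{-\lambda\tau}\phi_n$. By (\ref{eq:resolvent}), for almost every $\tau_1\in(T_n/2,T_n)$,
\begin{multline*}
L_n\int\big(\bar\rho+f(0)\big)v_{R_n}\cdot\phi_n=e^{-\lambda\tau_1}\int(\rho u_n)(\tau_1)\cdot\phi_n \\
+\int_0^{\tau_1}e^{-\lambda\tau}\int\Big(u_n\cdot(g_n+g_n'+g_n'')+\lambda(\rho-\bar\rho)\,u_n\cdot\phi_n-\rho\,u_n\otimes u_n:\nabla\phi_n\Big).
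\end{multline*}
By (\ref{eq:pair}), the term containing $\bar\rho$ on the left has modulus at least $L_n$. The contributions of $f$ add up to at most $I_n\leq L_n/4$.

By (\ref{eq:residual}) and (\ref{eq:local}), the contribution of $g_n'$ is at most $CH_n(MR_n)^{\beta-1/2}=CM^{\beta-1/2}L_n$, with $C$ independent of $M$. We fix $M$ so that this is at most $L_n/4$.

Since $\kappa>3/2$, we have $\|\phi_n\|_{L^2}\leq C$. The first term on the right is then at most $Ce^{-\sigma\tau_1/2}R_n^{1/2}L_n$. As $\tau_1\geq TR_n^2/2$, this is at most $L_n/4$ for $R_n$ large.

By (\ref{eq:pair}), (\ref{eq:residual}) and (\ref{eq:delta}), the remaining terms are bounded by the right hand side of (\ref{eq:main}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}} \label{sec:proof1}

We use blocks with
\begin{equation} \label{eq:type1}
S_n=R_n^{1/2}, \qquad L_n=R_n^{\beta-1/90}.
\end{equation}

\paragraph{Size of the data :} Let $\alpha=1/100$. By (\ref{eq:pair}),
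\[ \|U_n\|_{C^{0,\alpha}}\leq C\ell_n^{-1-\alpha}L_nR_n^{-1-\beta}=C(2M/d_n)^{1+\alpha}R_n^{\alpha-1/90}. \]
Once $d_n$ is chosen, we take $R_n\geq n$ so large that this is at most $2^{-n}\eps$. Then $\|u_0\|_{C^{0,\alpha}}\leq\eps$.

\paragraph{Growth of the solution :} By (\ref{eq:bounds}), the second and third terms of (\ref{eq:main}) are at most
\[ CH_nS_n^{1/2-\kappa}=CL_nR_n^{-1/4-\beta/2} \qquad\text{and}\qquad CH_n^2S_n^{-\kappa}=CL_n^2R_n^{-3\beta/2}\leq CL_nR_n^{-\beta/2}. \]
For $n$ large, both are absorbed by the left hand side. For the first term we write
\[ \int u_n\cdot g_n=-2\int_0^\infty\!\!\int e^{s\Delta}u_n\cdot\Delta e^{s\Delta}g_n\ud\xi\ud s. \]
By (\ref{eq:residual}), $\|\Delta e^{s\Delta}g_n\|_{L^1}\leq CS_n^{3-\kappa}\min(S_n^{-2},s^{-1})$. Hence
\[ \Big|\int u_n\cdot g_n\Big|\leq CS_n^{2-\kappa}\|u_n\|_{\Bes}=CR_n^{\beta/2}\|u_n\|_{\Bes}. \]
This norm is invariant under translations and under the scaling. So (\ref{eq:main}) gives, for all large $n$,
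\[ \operatorname*{ess\,sup}_{0<t<T}\|u(t)\|_{\Bes}\geq cL_nR_n^{-\beta/2}=cR_n^{\beta/2-1/90}. \]
Since $\beta/2>1/80$, the right hand side tends to infinity. \hfill$\square$

\begin{remark}
The same proof applies to a single block with the smooth density $\rho_0=1+h_1$, in which case $f=0$. For any $T,\eps>0$ it gives smooth data, with $1\leq\rho_0\leq K_0$, $u_0\in C^\infty_c(\mathbf B)$ and $\|u_0\|_{C^{0,1/100}}\leq\eps$, such that the $\Bes$ norm of every weak solution exceeds $1/\eps$ before time $T$.
\end{remark}

\subsection{Proof of Theorem \ref{thm:2}}

We now let the flow focus down to the viscous scale, by taking $S_n=1$. To keep the nonlinear terms small, we use many blocks of small amplitude.

\paragraph{Choice of the blocks :} Let $(\gamma_j)_{j\geq1}$ be a sequence which takes each rational value in $(0,2/5]$ infinitely often, and no other value. The $j$-th \emph{group} consists of $\lceil R^{3\gamma_j+5\beta/2}\rceil$ consecutive blocks with the same parameters
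\[ R_n=R, \qquad S_n=1, \qquad L_n=R^{-\gamma_j}, \]
where $R=R_{(j)}\geq\max(j,R_0)$. These parameters satisfy (\ref{eq:param}). By (\ref{eq:Un}), the sum of $\|U_n\|_{L^3}^3$ over the group is at most $CR^{-\beta/2}$.

After each group we insert one block of the form (\ref{eq:type1}). The supports are disjoint, so $\|u_0\|_{L^3}\leq\eps$ if all the radii $R_n$ are taken large enough, and we let them tend to infinity. By Subsection \ref{sec:proof1}, the inserted blocks prevent any weak solution from being in $L^\infty(0,T;L^3)$.

Suppose now that $u\in L^q(0,T;L^r)$, with $2\leq q<\infty$ and $2/q+3/r=1$. From here on, constants may depend on $q$.

\paragraph{Choice of the exponents :} Let $\nu=0$ if $q\geq5/2$, and $\nu=\beta$ otherwise. We claim that there is a rational $\gamma\in(0,2/5]$ such that, with $\theta=1-\gamma$,
\begin{equation} \label{eq:exponents}
1<2\theta<q, \qquad \theta\Big(1+\frac4q\Big)<\kappa, \qquad (q-3)\gamma+q\nu<\frac{5\beta}2.
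\end{equation}
If $q\leq3$, we take $\gamma=2/5$. If $q>3$, the first condition always holds, and the second reads
\[ \gamma>\gamma_*:=\frac{4-q+\beta q}{q+4}. \]
If $\gamma_*\leq0$, any small $\gamma$ is suitable. Otherwise $q<4/(1-\beta)<4.2$ and $\gamma_*<2/5$. Using $(q-3)(4-q)\leq1/4<10\beta$, we find
\[ (q-3)\gamma_*\leq\frac{10\beta+1.2\times4.2\,\beta}7<\frac{5\beta}2. \]
So any rational $\gamma$ slightly larger than $\gamma_*$ is suitable.

\paragraph{Upper bound :} For every $n$, set
\[ \eps_n=\Big(\int_0^{T_n}e^{-\sigma\tau/2}\|u_n(\tau)\|_{L^r}^{2\theta}\ud\tau\Big)^{1/(2\theta)}. \]
Let $k(\tau)=\tau^se^{-\sigma\tau/2}$, with $s>0$ small. Since $2\theta<q$, H\"older's inequality and the scaling give
\[ \eps_n^q\leq C\int_0^{T_n}k(\tau)\|u_n(\tau)\|_{L^r}^q\ud\tau=C\int_0^Tk(t/\ell_n^2)\|u(t)\|_{L^r}^q\ud t. \]
As $\ell_{n+1}\leq\ell_n/2$, the sum $\sum_nk(t/\ell_n^2)$ is bounded uniformly in $t$. Therefore
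\begin{equation} \label{eq:sum}
\sum_n\eps_n^q<\infty.\end{equation}

\paragraph{Lower bound :} Consider a block in a group with $\gamma_j=\gamma$ and $j$ large. Since $S_n=1$, we have $|g_n|\leq C|\xi|^{-\kappa-1}$. The $L^{r'}(\Omega_n)$ norm of $|\xi|^{-\kappa-1}=|\xi|^{\beta-3}$ is always at most $CR^\beta$. It is bounded when $q\geq5/2$, because then $3/r\geq1/5>\beta$. So the first two terms of (\ref{eq:main}) are at most $CR^\nu\eps_n$.

Since $3(1-2/r)=1+4/q$, the second condition in (\ref{eq:exponents}) says that $|\xi|^{-\kappa}$ belongs to $L^m(|\xi|>1)$, where $1/m=\theta(1-2/r)$. By H\"older's inequality,
\[ \int_{\Omega_n}|\xi|^{-\kappa}|v|^2\leq C\|v\|_{L^r}^{2\theta}\|v\|_{L^2(\Omega_n)}^{2-2\theta} \]
for any $v$. We apply this to $u_n$ and to $\delta_n$. By (\ref{eq:bounds}), $\|\delta_n(\tau)\|_{L^r}^{2\theta}\leq C\tau^{2\theta-1}e^{\sigma\tau/2}\eps_n^{2\theta}$. Thus (\ref{eq:main}) becomes
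\begin{equation} \label{eq:final}
L_n\leq CR^\nu\eps_n+C\eps_n^{2\theta}H_n^{2-2\theta}.
\end{equation}

If $\eps_n\leq L_n$, the last term is at most $CL_n^2R^{(1-2\beta)\gamma}=CL_nR^{-2\beta\gamma}$, and it is absorbed for $j$ large. So $\eps_n\geq cR^{-\gamma-\nu}$, and this bound also holds if $\eps_n>L_n$. The sum of $\eps_n^q$ over the group is then at least
\[ cR^{5\beta/2-(q-3)\gamma-q\nu}. \]
By (\ref{eq:exponents}) this tends to infinity along the groups with $\gamma_j=\gamma$, which contradicts (\ref{eq:sum}). \hfill$\square$

\begin{remark}
The classes with $3\leq r\leq5$ are already lost for H\"older data. In the proof of Theorem \ref{thm:1}, replace $S_n$ by $1$ in every second block. For $5\leq q<\infty$, these blocks satisfy (\ref{eq:final}) with $\theta=1$ and $\nu=0$. Since $L_n\to\infty$, the numbers $\eps_n$ are unbounded, so $u\notin L^q(0,T;L^r)$.
\end{remark}

\appendix
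\section{Appendix}

\subsection{Proof of Lemma \ref{lem:laminate}} \label{ap:laminate}
Let $h\geq0$ be a smooth function on $\T$ which vanishes exactly on $[0,1/2]$. Let $W_k$ solve (\ref{eq:cell}) for the profile $1/k+kh$. The real part of (\ref{eq:cellenergy}) gives
\[ k\Re\lambda\,\langle h|W_k|^2\rangle+\langle|\p_yW_k|^2\rangle\leq\|W_k\|_{L^2}. \]
By the Poincar\'e inequality $\|W\|_{L^2}^2\leq C\langle h|W|^2+|\p_yW|^2\rangle$, the sequence is bounded in $H^1(\T)$, and $\langle h|W_k|^2\rangle\to0$. Any weak limit $W$ therefore vanishes on $[1/2,1]$ and solves $-\p_y^2W=1$ on $(0,1/2)$. So $W=y(1/2-y)/2$ on that interval, and $\langle W_k\rangle\to1/96>0$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:geometry}} \label{ap:geometry}
The quotient $\R^3_*/\Lambda^{\Z}$ is the three-dimensional manifold $\mathbf S^1\times\mathbf S^2$. By general position, it contains two smooth simple loops, of degrees $1$ and $4$ along the first factor, which meet at a single point with distinct tangents. We may arrange that each loop contains, away from that point, a short segment traversed in the direction $e_1$.

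Take a thin regular neighbourhood of the union of the loops, with Lipschitz boundary, which along these two segments is a tube of square section with faces parallel to the coordinate planes. Remove one cube from each tube. What remains is a Lipschitz domain whose closure is simply connected, so it lifts to a domain $N\subset\R^3_*$.

Let $E_k$ be the lift of the cube on the loop of degree $k$ whose left face lies on $\p N$. Going once around this loop multiplies a lifted point by $\Lambda^k$. Hence the right face of $E_k$ lies on $\p(\Lambda^kN)$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:energy}} \label{ap:energy}
We combine (\ref{eq:energy}), identity (\ref{eq:weak}) with $\Phi=U$, and the continuity equation tested against $|U|^2$. For almost every $t$ this gives
\begin{multline*}
\int(\rho|u-U|^2)(t)\leq\int\rho_0|u_0-U|^2+2\int_0^t\!\!\int\big(\nabla u:\nabla U-|\nabla u|^2\big) \\
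+\int_0^t\!\!\int\big(\rho u\cdot\nabla|U|^2-2\rho u\otimes u:\nabla U\big).
\end{multline*}
The second term on the right is at most $t\|\nabla U\|_{L^2}^2/2$. Since $1\leq\rho\leq K$ and $\|u(t)\|_{L^2}^2\leq KC_0^2$, the last one is at most $t$ times a constant depending only on $U$, $K$ and $C_0$. \hfill$\square$

\end{document}
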